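\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\HH}{{\cal H}}
\newcommand{\GG}{{\cal G}}
\newcommand{\eop}{\hfill$\square$\vskip 2mm}

\begin{document}
\title{The modular functor conjecture for\\ quantum higher Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a split simple group with trivial center. Let $S$ be an oriented
surface with punctures, or marked boundary points, or both, which admits an
ideal triangulation. The higher Teichm\"uller space of $S$ consists of the
positive framed $G$-local systems; for $G=PGL_3$ these are the convex
projective structures of \cite{FG1}. Each triangulation gives global
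coordinates whose logarithms have constant Poisson brackets. Turning the
logarithms into self-adjoint operators, and the flips into products of quantum
dilogarithms, one gets a Hilbert space $\HH_{S,\chi}$ for every $\hbar>0$ and
every value $\chi$ of the Casimirs. It carries a projective unitary
representation of the mapping class group. This construction is due to Fock and
Goncharov \cite{FG4}, and for general $G$ to Goncharov and Shen \cite{GS}.

The central conjecture about these representations \cite{FG4}, \cite{GS} says
that they form a {\it modular functor}. Cut $S$ along a loop $\gamma$, and
shrink the two new boundary circles to punctures, getting a surface $S_\gamma$.
Then there should be a natural unitary isomorphism
\begin{equation}\label{mf}
\int^{\oplus}_{\ga^+}\HH_{S_\gamma,\,\chi,\lambda,\lambda^*}\,d\lambda
\ \stackrel{\sim}{\longrightarrow}\ \HH_{S,\chi},
\end{equation}
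equivariant under the mapping classes preserving $\gamma$. Here $\lambda$ runs
over the positive Weyl chamber and records the eigenvalues of the monodromy
along $\gamma$.

For $PGL_2$ this is a theorem of Teschner \cite{T}, resting on Kashaev's
spectral analysis of the Dehn twist \cite{K}. For $PGL_n$, Schrader and Shapiro
related the problem to a $q$-deformed Toda chain \cite{SS1}, studied its
Whittaker eigenfunctions \cite{SS2}, and proved an algebraic form of the
conjecture \cite{SS3}. These approaches to (\ref{mf}) rely on explicit
eigenfunctions. We know of no earlier proof of (\ref{mf}) outside type $A$.

In this paper we prove (\ref{mf}) for every $G$, every $\hbar>0$, every $\chi$
and every essential loop (Theorem \ref{main}). We show that the Dehn twist acts
by a Gaussian function of $\lambda$, and that cuts along disjoint loops commute.
It follows that in every Lie type the positive representations of a split real
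quantum group are closed under tensor products, as conjectured by Frenkel and Ip
\cite{FI}.

We use no eigenfunctions. Under repeated Dehn twists a triangulation spirals
around $\gamma$ and converges to a triangulation of $S_\gamma$, an idea going
back to Thurston and used in \cite{FG2}. We regard the quantum Dehn twist as the
time evolution of a scattering problem, and define (\ref{mf}) as its wave
operator. The real issue is surjectivity, that is, asymptotic completeness. It
comes from total positivity: the Cartan part of the monodromy increases with each
twist, and it is bounded by quantities which the twist preserves. The classical
model for this is Moser's scattering theory of the Toda chain \cite{M}. The
analytic tools are Cook's method and the ideas of Kato, Putnam and Lavine on
smooth operators and repulsive potentials \cite{RS}.

The paper is about the unitary form of the conjecture. We do not describe the
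image of the Schwartz space of \cite{FG4} under (\ref{mf}), and we do not treat
closed surfaces without punctures.

\section{Cutting an ideal triangulation along a loop}

\paragraph{1. The coordinates.}
Let $\ga$ be the real Cartan subalgebra, $r=\dim\ga$. Let $\alpha_i$ and
$\alpha_i^\vee$ be the simple roots and coroots, $\ga^+$ the open positive
chamber, and $\mu^*=-w_0\mu$. Fix an invariant inner product on $\ga$, and define
$\rho=\rho^*\in\ga$ by $(\rho,\alpha_i^\vee)=1$.

A {\it decoration} of a triangle is a choice of a corner and of a reduced word
for $w_0$. By a triangulation we mean an ideal triangulation with decorated
triangles; self-folded triangles are allowed. All coordinates are logarithmic.
A triangle $t$ has {\it internal} coordinates, and a vector $x_s\in\ga$ for each
side $s$, whose components $\alpha_i(x_s)$ are the frozen coordinates. They span
a space $\Lambda_t$ with a constant skew-symmetric bracket. The coordinates of a
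triangulation $\Delta$ are the internal ones, the $x_s$ on the boundary of $S$,
and
$$x_e=x_s+x_{s'}^*$$
for each interior edge $e$, crossed from the side $s$ to the side $s'$. They span
a subspace $\Lambda_\Delta\subset\bigoplus_t\Lambda_t$, with the induced bracket.

We use the following three facts. They come from \cite{FG2}, \cite{FG3} and, for
all $G$, from \cite{GS}; see also \cite{IO}.

\vskip 2mm
{\bf (A)} A path entering $t$ through $s$ and leaving through $s'$ cuts off a
corner $c$. Its holonomy is $\exp(x_s^*)\,u\,\exp(x_{s'})$, where $u$ depends only
on the internal coordinates. It lies in the Borel subgroup $B^+$ if $c$ is on the
left, and in $B^-$ if $c$ is on the right. The logarithm $\kappa_c\in\ga$ of its
Cartan part is linear in the coordinates, and reversing the path replaces it by
$\kappa_c^*$. If $t$ is decorated at $c$, then $u$ is a product of Cartan
elements and elementary unipotents $u_i^\pm(a)$, taken along the reduced word,
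with monomial parameters. In this case the holonomy determines $x_s$, $x_{s'}$
and the internal coordinates.

{\bf (B)} $\kappa_c$ commutes with the internal coordinates and with the side
opposite to $c$. For the exit side $s'$,
$$\{(\nu,x_{s'}),(\mu,\kappa_c)\}=\pm\tfrac12(\mu,\nu),$$
with the plus sign if $c$ is on the left. This formula fixes the sign of the
bracket and the scale of the inner product.

{\bf (C)} A change of decoration is a sequence of mutations at internal
coordinates. To describe the flip at an edge $e$, take the path across its
quadrilateral $Q$, from a side $L$ to the opposite side $R$, which turns left in
a triangle $t^+$ and then right in a triangle $t^-$. Decorate $t^\pm$ at the
corners cut off by this path. The flip is the sequence of mutations which moves
all the factors $u^-$ of the holonomy to the left of the factors $u^+$. Here
$u_i^+$ commutes with $u_j^-$ for $i\ne j$, and each use of the relation
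$$u_i^+(a)\,u_i^-(b)=u_i^-\Bigl(\frac b{1+ab}\Bigr)\,(1+ab)^{\alpha_i^\vee}\,
u_i^+\Bigl(\frac a{1+ab}\Bigr)$$
is a mutation at the coordinate $(ab)^{\pm1}$.
\vskip 2mm

The {\it length} of a path is the sum of the $\kappa_c$ over the corners it cuts
off. A path may also start at the center of a triangle; its first segment, ending
on a side $s$, has length $x_s$. It may end at a center in the same way. The
length of the path going around a vertex is called the {\it vertex sum}. By (B)
it commutes with the internal coordinates and with those of the interior edges.
The vertex sum at a puncture is the Casimir of that puncture.

\paragraph{2. The linear part of a flip.}
Flips and changes of decoration are called {\it moves}. Like any sequence of
mutations, a move can be written as $A\circ N_l\circ\dots\circ N_1$. Here $A$ is
linear and preserves the bracket, and $N_k$ acts on linear forms by
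$$w\longmapsto w+c_k(w)\log(1+e^{y_k}),$$
where $y_k$ is a linear form and $c_k(w)$ is a fixed multiple of $\{w,y_k\}$.

For the flip (C) we take $A$ to be the map obtained by replacing each factor
$1+ab$ by $1$. Then $y_k$ is the value of $\log(ab)$ at the $k$-th step of this
truncated computation. Let $\kappa_{LR}$ be the length of the path from $L$ to
$R$. Since $\exp(x_e)$ stands between the $u^+$'s and the $u^-$'s, we have
\begin{equation}\label{yk}
y_k=-\alpha_{i_k}(x_e)+\mbox{(internal coordinates)},\qquad
c_k(\kappa_{LR})=\alpha_{i_k}^\vee .
\end{equation}
Every simple root occurs among the $\alpha_{i_k}$.

After the flip the path turns right and then left. Denote the new triangles by
$\widetilde t^{\,-}$ and $\widetilde t^{\,+}$ accordingly.

\begin{lemma}\label{linear}
The map $A$ identifies the internal coordinates of $t^\pm$ with those of
$\widetilde t^{\,\pm}$. It preserves $\kappa_{LR}$ and the four vertex sums of
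$Q$. It also preserves the lengths of the paths from the center of $t^\pm$ to
$L$, to $R$, and to the third side of $t^\pm$.
\end{lemma}

{\bf Proof}. In the truncated computation all $u^+$'s commute with all $u^-$'s.
So if we erase the $u^-$'s from the holonomy, we get the same element of $B^+$
before and after the flip. This element is the holonomy of $t^+$, respectively
$\widetilde t^{\,+}$, multiplied by the Cartan part of the other triangle. By (A)
it determines the internal coordinates, $\kappa_{LR}$, and the lengths from the
center to $L$ and $R$. The same applies to $t^-$.

A vertex sum is the Cartan part of a triangular holonomy, so the flip preserves
it. Each $N_k$ preserves it too, and hence so does $A$. Finally, consider the
vertex between $L$ and the third side of $t^+$. Its vertex sum is the length from
$L$ to the center, plus the length from the center to the third side, plus a form
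in the internal coordinates. This gives the last claim for $t^+$, and $t^-$ is
similar. \eop

\paragraph{3. The cut triangulation.}
A simple loop is {\it essential} if it does not bound a disc with at most one
puncture. Let $\gamma$ be a union of disjoint, pairwise non-isotopic, oriented
essential loops $\gamma_j$, in minimal position with respect to $\Delta$. Let
$P_j\in\ga\otimes\Lambda_\Delta$ be the length of $\gamma_j$.

An edge is {\it positive} if some arc of $\gamma$ turns left just before crossing
it and right just after. It is {\it negative} if some arc turns right and then
left, and {\it neutral} otherwise. This does not depend on the orientation of the
arc. No edge is both positive and negative, since $\gamma$ is simple. A flip is
named after its edge; a negative flip is the inverse of a positive one. By (B),
$P_j$ commutes with the internal coordinates, and
\begin{equation}\label{shear}
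\{x_e,(\mu,P_j)\}=\sum\pm\mu\ \mbox{ or }\ \pm\mu^* .
\end{equation}
The sum is over the crossings of $e$ at which $\gamma_j$ changes its turning
direction, and the sign is that of $e$.

The arcs of $\gamma$ divide each triangle into a central piece and several other
pieces. In $S_\gamma$ the central piece is an ideal triangle, and the others are
bigons. The bigons form chains, and no chain is closed, by our assumptions on
$\gamma$. Collapsing each chain to an edge gives a triangulation $\Delta/\gamma$
of $S_\gamma$, with the same decorated triangles as $\Delta$. Define a linear map
$$\pi:\Lambda_{\Delta/\gamma}\longrightarrow\Lambda_\Delta$$
as follows. It is the identity on the internal and the boundary coordinates. It
sends the coordinate of an interior edge to the length of the path which joins
the two centers through the corresponding chain.

\begin{proposition}\label{cut}
a) The map $\pi$ preserves the bracket. It sends the Casimirs of the two punctures
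created by $\gamma_j$ to $P_j$ and $P_j^*$, and the other vertex sums to
themselves.

b) Under a change of decoration or a neutral flip, $\Delta/\gamma$ undergoes the
same move. The map $\pi$ intertwines the linear parts and the forms $y_k$ of the
two moves. The $P_j$ commute with the $y_k$ and are preserved by $A$.

c) A positive flip does not change $\Delta/\gamma$, and its linear part $A$
preserves $\pi$ and the $P_j$.

d) Let $\gamma$ be one loop, of length $P$. Then no nonzero $(\mu,P)$ is central,
and the image of $\pi$ is the space $P^\perp$ of all forms commuting with $P$.
\end{proposition}

{\bf Proof}. a) The loops divide each edge of $\Delta$ into pieces, and each piece
is crossed by exactly one of the paths defining $\pi$. Compute the bracket of two
elements of the image triangle by triangle. The terms in which both arguments come
from the central piece add up to the bracket of $\Lambda_{\Delta/\gamma}$.

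By (B), the other terms form a sum over the sides, and over the pairs of distinct
pieces of a side, of expressions $\pm\frac12(\mu,\nu)$. Here $\mu,\nu$ are the
coefficients of the two paths, oriented out of the triangle, and the sign records
which path is on the left. (Two paths cutting off the same corner contribute
opposite terms on its two sides, as they should.) Seen from the neighboring
triangle, the order of the paths is reversed and $\mu,\nu$ become $\mu^*,\nu^*$.
So these terms cancel in pairs.

A path around a new puncture meets one piece for each arc of $\gamma_j$, and this
piece contributes the $\kappa_c$ of the corner cut off by the arc. The total is
$P_j$ or $P_j^*$. A path around an old vertex likewise meets each of its corners
once.

b) For a neutral flip, $\gamma$ meets $Q$ only in arcs going around vertices. So
$Q$ reappears in $\Delta/\gamma$, and the bigons in $Q$ contribute to $\pi$ and
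$P_j$ only vertex sums of $Q$. These commute with the $y_k$ and are preserved by
$A$. For a change of decoration, replace the vertex sums by the $\kappa_c$.

c) Now each arc of $\gamma$ in $Q$ goes around a vertex or joins $L$ to $R$. The
central pieces are joined to the same pieces of the sides before and after the
flip. Each path defining $\pi$ or $P_j$ meets $Q$ in paths listed in Lemma
\ref{linear}.

d) By b) and c) it suffices to consider one triangulation. Take a marked point or
a puncture $p$, and an edge $a$ with both ends at $p$ which is parallel to
$\gamma$. Let $t$ be the triangle adjacent to $a$ on the side of $\gamma$, and let
$b,c$ be its other edges. They are distinct, since $\gamma$ is essential. The loop
$\gamma$ runs through $t$ along $a$, and then goes around $p$. It changes its
turning direction exactly twice, on $b$ and on $c$. By (\ref{shear}) no nonzero
$(\mu,P)$ is central, so $P^\perp$ has codimension $r$. It contains the image of
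$\pi$ by a).

All edges except $b,c$ are neutral, so their coordinates lie in the image. The
bigon of $t$ adjacent to the arc along $a$ is a chain by itself. It gives
$x_b+x_c$, up to internal coordinates. So the image has codimension at most $r$.
\eop

\section{The quantum cutting operator}

\paragraph{1. Quantization.}
Multiply the bracket by $2\pi\hbar$, and rescale the inner product on $\ga$ so that
(B) remains valid. Let $\HH_\Delta$ be the irreducible representation of the Weyl
relations $[w,w']=i\{w,w'\}$, $w,w'\in\Lambda_\Delta$, with central character
$\chi$. We write $w$ also for the corresponding self-adjoint operator. A
{\it Schwartz vector} is an ordinary Schwartz function in a Schr\"odinger model.

The quantum logarithm of \cite{FG4} is
$$\varphi^\hbar(y)=\int_\R\log(1+e^{y+\hbar s})\,\frac{ds}{4\cosh^2(s/2)}.$$
A move is quantized by the unitary operator
$$K=M\,\Phi_l\cdots\Phi_1:\ \HH_\Delta\longrightarrow\HH_{\Delta'} .$$
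Here $M$ is a metaplectic operator implementing $A$. The quantum dilogarithm
$\Phi_k$ is $\exp(i\sigma_kF_k(y_k))$, where $F_k(y)=\int_{-\infty}^y\varphi_k$,
the function $\varphi_k$ is $\varphi^{\hbar_k}$ for a positive multiple $\hbar_k$
of $\hbar$, and the real constant $\sigma_k$ is such that
\begin{equation}\label{conj}
\Phi_k^{-1}\,w\,\Phi_k=w+c_k(w)\,\varphi_k(y_k).
\end{equation}

We rely on the following theorem of \cite{FG4}, \cite{GS}: {\it two sequences of
moves with the same ends give operators which differ by a scalar.} The relations
between moves are checked inside polygons, so they persist when sides are glued,
and self-folded triangles need no separate treatment. These operators identify the
spaces $\HH_\Delta$ with a single space $\HH_{S,\chi}$. A mapping class $f$
preserving $\chi$ acts by the operator of a sequence of moves from $\Delta$ to
$f^{-1}\Delta$, followed by relabeling.

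The integral formula shows that, for some $c,C,\theta>0$,
\begin{equation}\label{phi}
c\min(1,e^y)\le\varphi_k(y)\le Ce^{2\theta y},\qquad
|\Phi_k(y)-1|\le C\min(1,\varphi_k(y)).
\end{equation}
For the last inequality, note that $\varphi_k$ is a convolution of log-concave
functions, so $F_k\le C\varphi_k$ on $y\le0$. The operators $\Phi_k$ and $M$
preserve the Schwartz vectors.

\paragraph{2. The limit of a move.}
Let $\gamma$ be as in Section 2.3. For $\mu=(\mu_j)$, $\mu_j\in\ga$, put
$$T(\mu)=\exp\Bigl(-i\sum_j(\mu_j,P_j)\Bigr),\qquad
d(\mu)=\min_{i,j}\alpha_i(\mu_j).$$
Let $K$ be the operator of a sequence of moves, possibly followed by a relabeling
which preserves each $\gamma_j$. We may assume that each positive flip has the form
(C), and that each negative flip is inverse to such a flip. Denote by $K^\gamma$
the operator obtained by deleting the factors $\Phi_k$ of all the non-neutral
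flips. By Proposition \ref{cut} it intertwines the $P_j$.

\begin{lemma}\label{limit}
For each $N$ there is a Schwartz seminorm $\|\cdot\|_N$ such that
$$\|(K-K^\gamma)\,T(\mu)\,\xi\|\le d(\mu)^{-N}\|\xi\|_N\qquad
\mbox{if }d(\mu)\ge1 .$$
\end{lemma}

{\bf Proof}. By (\ref{yk}) and (\ref{shear}), conjugation by $T(\mu)$ turns a
deleted factor into $\Phi_k(y_k-s)^{\pm1}$ with $s\ge d(\mu)$. By (\ref{phi}), this
differs from $1$ by $O(s^{-N})$ on Schwartz vectors. The other factors commute with
$T(\mu)$ and preserve the Schwartz vectors. Delete the factors one at a time,
starting from the right. \eop

Thus $K^\gamma$ is the strong limit of $T(\mu)^{-1}KT(\mu)$ as $d(\mu)\to\infty$.
It depends only on $K$, and $K\mapsto K^\gamma$ respects products. The deletion
rule also shows that $K^{\gamma\cup\delta}=(K^\delta)^\gamma$.

Let $\gamma$ be one loop. By Proposition \ref{cut}d) and the Stone--von Neumann
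theorem, the spectral decomposition of $P$ is
\begin{equation}\label{spec}
\HH_\Delta=\int^\oplus_{\ga}\HH_{\Delta/\gamma,\,\chi,\lambda,\lambda^*}\,d\lambda .
\end{equation}
On each fiber $\Lambda_{\Delta/\gamma}$ acts irreducibly through $\pi$, with the
indicated Casimirs. Parts b) and c) of the same proposition give:

\begin{lemma}\label{fiber}
The operator $K^\gamma$ is decomposable with respect to (\ref{spec}). Its fibers
are, up to phase, the operators of the induced sequence of moves on $S_\gamma$.
\end{lemma}

\paragraph{3. The Dehn twist.}
Call $\gamma$ {\it isolating} if each component of $S-\gamma$ contains a puncture or
a marked point. Every non-separating loop is isolating. An isolating loop is the
core of an annulus made of two triangles $t^+,t^-$ of some triangulation. It crosses
a positive edge $e$ and a negative edge $e'$. The flip at $e$, followed by
relabeling, represents a Dehn twist about $\gamma$. This fixes a direction of
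twisting, which we use for all loops. Let $U=U_\gamma$ be the operator of this
twist, and put
$$W=W_\gamma=\exp\bigl(-i(P,P)/2\bigr).$$

In the annulus, both $L$ and $R$ are the edge $e'$, which becomes the positive edge
after the flip. By Lemma \ref{linear}, $A$ gives it the coordinate
$$(\mbox{length from the center of $t^+$ to $R$})+
(\mbox{length from $L$ to the center of $t^-$})=x_e+P .$$
Moreover $A$ preserves $P$, the internal coordinates and the edges other than
$e,e'$. So after relabeling it is the map $(x_e,x_{e'})\mapsto(x_e+P,x_{e'}-P)$.
By (\ref{shear}) this map is implemented by $W$. Hence, up to a constant phase,
\begin{equation}\label{U}
U=W\,\Phi_l\cdots\Phi_1 .
\end{equation}

\begin{lemma}\label{gauss}
For any essential loop and any triangulation, $U^\gamma$ is a constant multiple
of $W$.
\end{lemma}

{\bf Proof}. The claim does not depend on the triangulation. For isolating loops it
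follows from (\ref{U}). Otherwise one side of $\gamma$ has no marked points or
punctures, so it has positive genus. Choose a non-separating loop $\delta$ in it.
Then $\gamma$ is isolating in $S_\delta$.

The twist is trivial on $S_\gamma$, so $U^\gamma=h(P_\gamma)$ for some function $h$,
by Lemma \ref{fiber}. Therefore $U^{\gamma\cup\delta}=h(P_\gamma)$. On the other
hand, Lemma \ref{fiber} for $\delta$ and the isolating case give
$U^{\gamma\cup\delta}=(U^\delta)^\gamma=h'(P_\delta)W$. The joint spectral measure
of $(P_\gamma,P_\delta)$ is equivalent to the Lebesgue measure on $\ga\times\ga$. So
$h'$ is constant. \eop

From now on we normalize $U$ by $U^\gamma=W$. If $K$ is as in Section 3.2, then
$KU$ and $UK$ agree up to a scalar. Passing to the limit shows that the scalar
is $1$.

\paragraph{4. The main result.}
Let $E_\gamma$ be the spectral projection of $P$ onto $\ga^+$. By (\ref{spec}), its
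image is the left hand side of (\ref{mf}).

\begin{theorem}\label{main}
For every essential loop $\gamma$, the strong limit
$$\Omega_\gamma=\lim_{n\to+\infty}U^{-n}W^n$$
exists on $E_\gamma\HH_\Delta$, and is a unitary operator from
$\int^\oplus_{\ga^+}\HH_{S_\gamma,\chi,\lambda,\lambda^*}\,d\lambda$ onto
$\HH_{S,\chi}$. It has the following properties.

{\bf 1.} $K\Omega_\gamma=\Omega_\gamma K^\gamma$ for every sequence of moves. Thus
$\Omega_\gamma$ does not depend on the triangulation.

{\bf 2.} A mapping class preserving $\chi$ and the oriented loop $\gamma$ acts on
the direct integral fiberwise. On each fiber it acts, up to phase, by the operator
of the induced mapping class of $S_\gamma$.

{\bf 3.} The Dehn twist acts by multiplication by $\exp(-i(\lambda,\lambda)/2)$.

{\bf 4.} Let $\delta$ be an essential loop disjoint from $\gamma$ and not isotopic
to it. Let $\Omega'_\gamma$ and $\Omega'_\delta$ be the direct integrals of the
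cutting operators of $S_\delta$ and $S_\gamma$, respectively. Then
$\Omega_\delta\Omega'_\gamma=\Omega_\gamma\Omega'_\delta$.
\end{theorem}

In this section we prove everything except that $\Omega_\gamma$ is onto. That is
done in Section 4.

\vskip 2mm
{\bf Existence of the limit}. Let $\zeta\in C_c^\infty(\ga^+)$. By the Fourier
transform,
\begin{equation}\label{packet}
W^n\zeta(P)=\int_\ga k_n(\mu)\,T(\mu)\,d\mu,\qquad
k_n(\mu)=\mbox{const}\int e^{i(\mu,\lambda)-in(\lambda,\lambda)/2}\zeta(\lambda)\,d\lambda .
\end{equation}
The $L^1$-norm of $k_n$ grows polynomially. The phase is stationary only at
$\mu=n\lambda$. So for small $\varepsilon>0$ the integral of $|k_n|$ over
$\{d(\mu)<\varepsilon n\}$ is $O(n^{-N})$ for all $N$.

Now allow several loops $\gamma_j$, and take $\eta=\prod_j\zeta_j(P_j)\,\xi$ with
$\xi$ a Schwartz vector. Lemma \ref{limit} gives
\begin{equation}\label{cook}
\Bigl\|(K-K^\gamma)\prod_jW_j^{n_j}\,\eta\Bigr\|\le
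(\max n_j)^{C}(\min n_j)^{-N}\|\xi\|'_N ,
\end{equation}
where $C$ does not depend on $N$, and $\|\cdot\|'_N$ is a Schwartz seminorm. For one
loop and $K=U$ we get $\sum_n\|(U-W)W^n\eta\|<\infty$. Such vectors $\eta$ span a
dense subspace of $E_\gamma\HH_\Delta$. So $\Omega_\gamma$ exists and is an isometry.

\vskip 2mm
{\bf Properties 1--3}. Let $K$ be as in Section 3.2. By (\ref{cook}),
$$K\Omega_\gamma\eta=\lim U^{-n}KW^n\eta=\lim U^{-n}K^\gamma W^n\eta
=\Omega_\gamma K^\gamma\eta .$$
It remains to use Lemmas \ref{fiber} and \ref{gauss}.

\vskip 2mm
{\bf Property 4}. The fibers of $U_\gamma^\delta$ are the twist operators of
$S_\delta$. They are correctly normalized, since
$(U_\gamma^\delta)^\gamma=W_\gamma$. So
$\Omega'_\gamma=\lim(U_\gamma^\delta)^{-n}W_\gamma^n$. For $\eta$ as above,
Property 1 gives
$$\Omega_\delta\Omega'_\gamma\eta=\lim_nU_\gamma^{-n}\Omega_\delta W_\gamma^n\eta
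=\lim_nU_\gamma^{-n}U_\delta^{-n}\,\Omega_\delta\,W_\delta^nW_\gamma^n\eta .$$
We claim that $\Omega_\delta$ can be omitted from the last expression. The error is
at most
$$\sum_{m\ge n}\|(U_\delta-W_\delta)\,W_\delta^mW_\gamma^n\eta\| .$$
Apply (\ref{cook}) to the loop $\delta$ alone, with $N=C+2$, and with $\xi$ replaced
by $W_\gamma^n\zeta_\gamma(P_\gamma)\xi$. The seminorms of this vector grow
polynomially in $n$. So for a large enough $b$, the terms with $m\ge n^b$ have sum
$o(1)$. The terms with $m\le n^b$ have sum $o(1)$ by (\ref{cook}) for
$\gamma\cup\delta$ with $N$ large, because $U_\delta^{\gamma\cup\delta}=W_\delta$.
This proves the claim. The resulting limit is symmetric in $\gamma$ and $\delta$,
since $U_\gamma$ and $U_\delta$ commute. \eop

\section{Asymptotic completeness}

In Sections 4.1--4.3 the loop $\gamma$ is isolating, and $U$ is given by (\ref{U}).
Let $\Lambda_0$ be spanned by the internal coordinates of $t^\pm$ and the components
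of $x_e,x_{e'}$. It contains the $y_k$ and the components of $P$, and it does not
depend on the ambient surface. So (\ref{U}) defines an operator in every
representation of $\Lambda_0$.

\paragraph{1. Monotonicity.}
Put $I=(\rho,P)$. It commutes with $W$, and by (\ref{yk})
\begin{equation}\label{incr}
\Phi_k^{-1}I\,\Phi_k=I+\varphi_k(y_k).
\end{equation}
So $I$ increases under the twist. We need an exponential form of this fact. Norms
are allowed to be infinite.

\begin{lemma}\label{mono}
Suppose that $c_k(w)\ge0$. Then for all small $\theta>0$ and all vectors $\psi$,
$$\|e^{-\theta w}\Phi_k\psi\|\le\|e^{-\theta w}\psi\|,\qquad
\|e^{\theta w}\psi\|\le\|e^{\theta w}\Phi_k\psi\| .$$
\end{lemma}

{\bf Proof}. Write $[w,y_k]=ig$, so that $c_k(w)=-g\sigma_k$. We may assume
$g\neq0$. Then $e^{-\theta w}$ shifts the variable $y=y_k$ by $-i\theta g$. We have
${\rm Re}\,\varphi_k(y+is)\ge0$ for $|s|\le\pi/2$, since $|1+e^{y+is}|\ge1$ there.
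Hence $\Phi_k$ is holomorphic and bounded by $1$ in the strip between $\R$ and
$\R-i\theta g$. This gives the first inequality. The second is the first one applied
to $\Phi_k^{-1}$ and $-w$. \eop

Let ${\cal D}$ be the space of vectors which lie, for every linear form $w$, in the
domain of $e^{\theta|w|}$ for some $\theta>0$. The operators of the moves preserve
${\cal D}$. Indeed, $|\Phi_k(y+is)|\le e^{C|s|(1+|y|)}$ for small $s$.

\paragraph{2. The orbits are bounded across the twist.}
\begin{proposition}\label{bound}
In every irreducible representation of $\Lambda_0$ there is a dense set of Schwartz
vectors $\psi$ such that
$$\sup_{n\ge0}\|w\,U^n\psi\|<\infty\qquad\mbox{for all $w\in\Lambda_0$ commuting with $P$.}$$
\end{proposition}

{\bf Proof}. Let $a$ be one of the two boundary edges of our annulus. Glue a triangle
$t_1$ to it. We get a triangulation $\Delta_1$ of an annulus with two marked points
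$p,p'$ on the outer circle and one on the inner circle. Take an irreducible
representation of $\Lambda_{\Delta_1}$, and a vector $\Psi\in{\cal D}$.

Let $w$ be a linear form in the coordinates of some triangulation of this annulus,
and let $K$ be the operator passing from $\Delta_1$ to that triangulation. Say that
$w$ is {\it bounded above} if $\sup_n\|e^{\theta w}KU^n\Psi\|<\infty$ for small
$\theta>0$. A form commuting with the twist operator is bounded above, since
$K\Psi\in{\cal D}$. A sum of commuting forms which are bounded above is bounded above,
by convexity of the exponential.

\vskip 2mm
{\it Step 1: $I$ is bounded above.} For a triangle $t$ with a side $s$ on the outer
circle, put
$$\ell(t,s)=(\rho,\ \kappa_c-\kappa_{c'}-\kappa_{c''}),$$
where $c$ is the corner opposite to $s$, and $c',c''$ are the other two. This form
involves only $x_s$ and the internal coordinates of $t$. Call $t$ an {\it ear} if it
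has two sides on the outer circle. The complement of an ear is an annulus of two
triangles, so the twist operator has the form (\ref{U}) and commutes with $\ell(t,s)$.
Thus $\ell(t,s)$ is bounded above for an ear.

Now let $t,t'$ be adjacent triangles with bases $s,s'$ on the outer circle, and with
a common apex on the inner one. Flipping their common edge produces an ear $t''$.
Consider the two paths across the quadrilateral which start at $s$ and at $s'$.
Exactly one of them turns left and then right. Suppose that it starts at $s$. From
its length subtract the vertex sums of the quadrilateral at the two ends of $s'$, and
pair the result with $\rho$. We get $\ell(t',s')$ before the flip, and $\ell(t'',s')$
after it. By (\ref{yk}) this form has $c_k=1$ at each step of the flip. Lemmas
\ref{linear} and \ref{mono} give
$$\|e^{\theta\ell(t',s')}\psi\|\le\|e^{\theta\ell(t'',s')}K_{\rm flip}\psi\| .$$
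So $\ell(t',s')$ is bounded above. Whether $t'$ follows or precedes $t$ along the
outer circle is determined by the orientation of the surface.

Flip the edge $a$ of $\Delta_1$. This flip is neutral, so it preserves $I$. The new
triangulation is a ring of three triangles, two of which, $t$ and $t'$, have bases
$s,s'$ on the outer circle. The argument above applies directly to one of the two.
It applies to the other after we flip the edge between the remaining two triangles,
and this flip does not affect its form $\ell$. So both $\ell(t,s)$ and $\ell(t',s')$
are bounded above. Comparing corners, we find
$$I=\ell(t,s)+\ell(t',s')+(\rho,\kappa_p+\kappa_{p'}),$$
where $\kappa_p,\kappa_{p'}$ are the vertex sums. The last term commutes with the
twist. The forms $I$, $\ell(t,s)$, $\ell(t',s')$ commute with each other, by (B). So
$I$ is bounded above.

\vskip 2mm
{\it Step 2: every $w\in\Lambda_{\Delta_1}$ commuting with $P$ is bounded above.}
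Such a form commutes with $W$. By (\ref{incr}), $c_k(I-\varepsilon w)\ge0$ for all $k$
if $\varepsilon>0$ is small. By Lemma \ref{mono} the norm
$\|e^{-\theta(I-\varepsilon w)}U^n\Psi\|$ does not increase with $n$. So
$\varepsilon w-I$ is bounded above. Adding $I$ proves the claim. It applies to $-w$
as well, so all moments of $w$ in the states $U^n\Psi$ are bounded.

\vskip 2mm
{\it Step 3: fixing the central character.} Write
$\Lambda_0=\Lambda_1\oplus{\mathfrak z}$, where ${\mathfrak z}$ is the kernel of the
bracket and $\Lambda_1$ contains the components of $P$. Let $\HH_1$ be the irreducible
representation of $\Lambda_1$, and let $\chi_0$ be a character of ${\mathfrak z}$.
Choose a central character of $\Lambda_{\Delta_1}$ which agrees with $\chi_0$ where
both are defined.

The corresponding representation has the form $L^2(\R^d;\HH_1\otimes\HH')$. Here
${\mathfrak z}$ acts by a character depending affinely on $z\in\R^d$, equal to
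$\chi_0$ at some point $z_0$. The operators $-i\partial/\partial z_j$ are linear forms
commuting with $\Lambda_1$, and in particular with $P$.

Take $\Psi=g(z)\,\psi\otimes\psi'$, where $g,\psi'$ are Gaussians and $\psi$ is a
finite sum of Hermite functions. Then
$$(U^n\Psi)(z)=g(z)\,U(z)^n\psi\otimes\psi',$$
where $U(z)$ is the operator (\ref{U}) in the fiber at $z$. It depends continuously
on $z$. Let $w\in\Lambda_1$ commute with $P$. By Step 2, $w\,U^n\Psi$ is bounded,
uniformly in $n$, in every Sobolev space of $\R^d$. By the Sobolev embedding theorem,
its value at $z_0$ is bounded. \eop

\paragraph{3. Every state escapes.}
\begin{theorem}\label{complete}
In every representation of $\Lambda_0$ the operators $W^{-n}U^n$ converge strongly,
and the limit takes values in the image of $E_\gamma$.
\end{theorem}

{\bf Proof}. The statement passes to direct integrals, so we may assume that the
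representation is irreducible. Realize it as $L^2(\ga)\otimes{\cal M}$, with
$P=-i\nabla$. Then $T(X)$ is the translation by $X\in\ga$, and $W=u\otimes1$, where
$u$ is the free Schr\"odinger evolution for unit time. The position and momentum
operators of ${\cal M}$ commute with $P$.

Take $\psi$ as in Proposition \ref{bound}. Put $\psi_n=U^n\psi$ and
$\psi_{n,k}=\Phi_{k-1}\cdots\Phi_1\psi_n$. By (\ref{incr}),
$$\beta_n^2:=\sum_k\langle\psi_{n,k},\varphi_k(y_k)\psi_{n,k}\rangle
=\langle\psi_{n+1},I\psi_{n+1}\rangle-\langle\psi_n,I\psi_n\rangle .$$
Since the expectations of $I$ are bounded, $\sum_n\beta_n^2<\infty$.

Let $B_k=\min(1,\varphi_k(y_k))^{1/2}$. Then $\|B_k\psi_{n,k}\|\le\beta_n$. By
(\ref{phi}), $|\Phi_k-1|\le CB_k^2$. It follows that
$\|\psi_{n,k}-\psi_n\|\le C\beta_n$, and hence $\|B_k\psi_n\|\le C\beta_n$.

Fix a Hermite function $m\in{\cal M}$, and let $\psi_n^m\in L^2(\ga)$ be the component
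of $\psi_n$ along it. Let $\GG$ be the convolution with $e^{-|X|^2/2}$. Put
$\xi=e^{-|X|^2/2}\otimes m$, and
$$f_n(X)=\langle T(X)\xi,\psi_n\rangle=(\GG\psi_n^m)(X).$$
We check that $f_n$ satisfies the hypotheses of Lemma \ref{scalar} of the Appendix.

For a compactly supported function $g$ on $\ga$ and a Schwartz vector $\xi'$, write
$$J_{\xi'}g=\int g(X)\,T(X)\xi'\,dX .$$
By Plancherel's theorem $\|J_{\xi'}g\|\le C(\xi')\|g\|$. By (\ref{yk}) and
(\ref{shear}), $T(X)^{-1}y_kT(X)=y_k-\alpha_i(X)$, where $i=i_k$. So for $\xi'=\xi$
and for $\xi'=W^{-1}\xi$, both of Gaussian type, and for any real $s$,
\begin{equation}\label{weight}
\|e^{sy_k}J_{\xi'}g\|\le C\,\|e^{-s\alpha_i}g\| .
\end{equation}

By (\ref{phi}), $B_k^{-1}\le C(1+e^{-y_k/2})$. Hence
$$|\langle g,f_n\rangle|\le\|B_k^{-1}J_\xi g\|\,\|B_k\psi_n\|
\le C\beta_n\,\|\max(1,e^{\alpha_i/2})\,g\| .$$
That is, $\|\min(1,e^{-\alpha_i/2})f_n\|\le C\beta_n$. This holds for every $i$, since
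every simple root occurs in (\ref{yk}).

Next, $f_{n+1}-uf_n=\sum_kr_{n,k}$, where
$$r_{n,k}(X)=\langle T(X)W^{-1}\xi,\ (\Phi_k-1)\psi_{n,k}\rangle .$$
By (\ref{phi}), $B_k\le C\min(1,e^{\theta y_k})$. Split $g$ according to the sign of
$\alpha_i$, and use (\ref{weight}) on the part where $\alpha_i>0$. We get
$$|\langle g,r_{n,k}\rangle|\le C\beta_n\|B_kJ_{W^{-1}\xi}\,g\|
\le C\beta_n\,\|\min(1,e^{-\theta\alpha_i})\,g\| .$$

So Lemma \ref{scalar} applies. It shows that $\GG^3u^{-n}\psi_n^m$ converges to a
function whose Fourier transform is supported in the closure of $\ga^+$. The operator
$\GG$ is a Gaussian function of $P$, and $\|P\psi_n\|$ is bounded. Therefore
$u^{-n}\psi_n^m$ itself converges to such a function. Finally, the positions and momenta
of ${\cal M}$ have bounded second moments in the states $\psi_n$. So finitely many
Hermite components approximate $\psi_n$ uniformly in $n$. Thus $W^{-n}\psi_n$ converges
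to a vector in the image of $E_\gamma$. \eop

\paragraph{4. End of the proof of Theorem \ref{main}.}
Let $\gamma$ be isolating, and use a triangulation containing the annulus. Given
$\psi$, put $\eta=\lim W^{-n}U^n\psi$. Then $\Omega_\gamma\eta=\psi$, so
$\Omega_\gamma$ is onto. By Property 1 this holds for every triangulation.

If $\gamma$ is not isolating, choose $\delta$ as in the proof of Lemma \ref{gauss}.
Then $\delta$ is isolating in $S$, and $\gamma$ is isolating in $S_\delta$. So
$\Omega_\delta\Omega'_\gamma$ is onto. By Property 4 it equals
$\Omega_\gamma\Omega'_\delta$. Hence $\Omega_\gamma$ is onto. \eop

\section{Monodromy and tensor products}

\paragraph{1. The meaning of $\lambda$.}
Let $Y=Y_0+Y_-$ be a finite linear combination of operators $e^w$. Assume that the
forms $w$ in $Y_0$ commute with $P$. Assume that each form in $Y_-$ satisfies
$T(\mu)^{-1}wT(\mu)=w-\beta(\mu)$ for a nonzero sum $\beta$ of positive roots. Call a
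polynomial times a Gaussian, with arbitrary center, a {\it test vector}.

\begin{proposition}\label{trace}
Suppose that $\langle Y^*\xi,U^n\psi\rangle=\langle\xi,U^n\psi'\rangle$ for all $n\ge0$
and all test vectors $\xi$. Then, for all $\zeta\in C_c^\infty(\ga^+)$ and all test
vectors $\xi$,
$$\langle\zeta(P)Y_0^*\xi,\ \Omega_\gamma^{-1}\psi\rangle
=\langle\zeta(P)\xi,\ \Omega_\gamma^{-1}\psi'\rangle .$$
\end{proposition}

{\bf Proof}. Apply the hypothesis to $T(\mu)\xi$, and integrate it against the kernel
$k_n$ of (\ref{packet}) over $\{d(\mu)\ge\varepsilon n\}$. The contribution of $Y_-$
is exponentially small. In the other terms, extending the integral to all of $\ga$
costs $o(1)$. Thus
$\langle W^n\zeta(P)Y_0^*\xi,U^n\psi\rangle-\langle W^n\zeta(P)\xi,U^n\psi'\rangle\to0$.
\eop

By \cite{FG4}, the hypothesis holds with $\psi'=Y\psi$ if $Y$ is a quantum regular
function invariant under the twist, and $\psi$ lies in the Schwartz space defined
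there. In the annulus, the monodromy along $\gamma$ is an upper triangular matrix
times a lower triangular one. So its trace in a representation $V$ has the form
$Y_0+Y_-$, where $Y_0=\sum_\nu e^{\nu(P)}$, summed over the weights of $V$. In this
sense $\Omega_\gamma$ diagonalizes the trace, with eigenvalue ${\rm Tr}_V(e^\lambda)$.

\paragraph{2. Positive representations.}
We use the cluster realization of \cite{Ip}, \cite{GS}. The positive representation
${\cal P}_\lambda$ of the modular double of the quantum group is the Hilbert space of
a disc with two marked points and one puncture, with Casimir $\lambda$. The tensor
product ${\cal P}_\lambda\otimes{\cal P}_\mu$ is the Hilbert space of the same disc
with two punctures. Each Chevalley generator is attached to a marked point. If one
triangle contains both boundary intervals at that point, the generator is expressed
through the coordinates of this triangle other than its third side.

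\begin{corollary}
For every $G$ there is a unitary equivalence of representations
$${\cal P}_\lambda\otimes{\cal P}_\mu\ \cong\ \int^\oplus_{\ga^+}
{\cal P}_\nu\otimes{\cal M}^\nu_{\lambda\mu}\,d\nu ,$$
where the multiplicity space ${\cal M}^\nu_{\lambda\mu}$ is the Hilbert space of the
sphere with three punctures and Casimirs $\lambda,\mu,\nu^*$.
\end{corollary}

{\bf Proof}. Cut along the loop enclosing both punctures. It misses the triangle just
described, and the twist can be realized by moves outside this triangle. So the
coordinates in question commute with $U$ and $W$, and $\Omega_\gamma$ intertwines the
generator. By Property 1, the same $\Omega_\gamma$ serves for both marked points. \eop

{\bf Remark}. For $PGL_2$ this is the theorem of Ponsot and Teschner \cite{PT}. The case
of $PGL_n$ is the subject of \cite{SS1}, \cite{SS2}.

\section{Appendix: free motion in a Weyl chamber}

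As before, $u$ is the free Schr\"odinger evolution on $L^2(\ga)$, and $\GG$ is the
convolution with a Gaussian. The point of the next lemma is that no mass is left at the
thresholds $\alpha_i(\lambda)=0$. We obtain this by comparison with the evolution of
functions which are anti-invariant under the Weyl group.

\begin{lemma}\label{scalar}
Let $f_n$ be a bounded sequence in $L^2(\ga)$, let $\theta>0$, and let
$\sum\beta_n^2<\infty$. Suppose that $\|\min(1,e^{-\alpha_i/2})f_n\|\le\beta_n$ for all
$i$, and that
$$f_{n+1}-uf_n=\sum_i\min(1,e^{-\theta\alpha_i})\,\varrho_{n,i},\qquad
\|\varrho_{n,i}\|\le\beta_n .$$
Then $u^{-n}\GG^2f_n$ converges, and the Fourier transform of the limit is supported in
the closure of $\ga^+$.
\end{lemma}

{\bf Proof}. Put $v_i=e^{-\theta|\alpha_i|}$. Let $h$ be anti-invariant under the Weyl
group, and $h_n=u^nh$. We first show that
\begin{equation}\label{smooth}
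\sum_n\|v_ih_n\|^2\le C\|h\|^2 .
\end{equation}
The operator $u^n$ is the product of a one-dimensional evolution in the variable
$s=\alpha_i(X)$ and a unitary operator in the orthogonal variables. On functions odd in
$s$, the kernel of the first factor is bounded by
$$C|n|^{-1/2}\,|\sin(c\,ss'/n)|\le C'|s|\,|s'|\,|n|^{-3/2}.$$
So the norms of $v_iu^nv_i$ on odd functions are summable over $n\in{\mathbb Z}$. The
$TT^*$ argument gives (\ref{smooth}).

Let ${\bf 1}_+$ be the indicator function of $\ga^+$. Put $\Theta=\GG\,{\bf 1}_+\GG$ and
$a_n=\langle h_n,\Theta f_n\rangle$. Then
$$a_{n+1}-a_n=\langle h_n,(u^{-1}\Theta u-\Theta)f_n\rangle
+\langle h_{n+1},\Theta(f_{n+1}-uf_n)\rangle .$$
Both $\GG$ and $\GG u$ have Gaussian kernels. So the kernel of $\Theta$ is bounded, for
each $i$, by
$$C\exp\bigl(-c|X-X'|^2-c\min(0,\alpha_i(X))^2\bigr).$$
The kernel of $u^{-1}\Theta u-\Theta$ is the integral over $\ga^+$ of a difference of
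two products of Gaussians. The same integral over all of $\ga$ vanishes. Hence, up to
sign, we may integrate over whichever of $\ga^+$ and its complement does not contain $X$.
It follows that this kernel is bounded by
$$C\sum_i\exp\bigl(-c|X-X'|^2-c\,\alpha_i(X)^2\bigr).$$
Together with the hypotheses, these bounds give
$$|a_{n+1}-a_n|\le C\beta_n\sum_i\bigl(\|v_ih_n\|+\|v_ih_{n+1}\|\bigr).$$
By (\ref{smooth}), $a_n$ is a Cauchy sequence, uniformly for $\|h\|\le1$. So
$u^{-n}{\rm Alt}(\Theta f_n)$ converges to some $\eta$, where ${\rm Alt}$ is the
alternating sum over the Weyl group.

By the first hypothesis, for each $R$ the norm of $f_n$ on $\{\min_i\alpha_i\le R\}$
tends to zero. Convolution with a Gaussian preserves this property. Hence
$\Theta f_n-\GG^2f_n\to0$ and ${\bf 1}_+{\rm Alt}(\GG^2f_n)-\GG^2f_n\to0$. Therefore
$\GG^2f_n-{\bf 1}_+u^n\eta\to0$. Finally,
$u^{-n}{\bf 1}_+u^n={\bf 1}_+(P+X/n)$ converges strongly to ${\bf 1}_+(P)$. So
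$u^{-n}\GG^2f_n\to{\bf 1}_+(P)\,\eta$. \eop

\end{document}
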